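# The namespace of wait-free renaming is governed by digit sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M(n)$ be the least number of names with which $n$ processes can solve wait-free renaming in read/write memory. It is known that $M(n)=2n-1$ for prime powers and that $M(n)\le 2n-2$ otherwise. We show that $2n-2$ is not optimal in general, and we determine the saving $2n-M(n)$ up to a constant factor for every $n$. It has the order of the least digit sum of $n$ in a prime base. In particular, $M(n)\ge 2n-\log_2(n+1)$ for all $n$, and $M(n)=2n-(\log n)^{1-o(1)}$ for almost all $n$.

## 1. The problem and the results

In *$M$-renaming*, at most $n$ asynchronous processes participate. They have distinct identifiers (IDs) from $[N]=\{1,\dots,N\}$ and communicate through read/write registers. Every process that does not crash must decide a name in $[M]$, and the decided names must be distinct. Let $M(n)$ be the least $M$ for which a deterministic protocol exists for every $N$. This agrees with the usual comparison-based formulation, since any protocol can be preceded by comparison-based $(2n-1)$-renaming.

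### Previous results

- Attiya, Bar-Noy, Dolev, Peleg and Reischuk [2] introduced renaming. Their algorithm gives $M(n)\le 2n-1$; see also [8].
- This bound was long believed optimal [13]. Castañeda and Rajsbaum [10] proved that it is optimal when $n$ is a prime power, and that $M(n)\le 2n-2$ for all other $n\ge2$.
- Attiya, Castañeda, Herlihy and Paz [3] studied lower bounds for these other $n$. They showed that $2n-2$ is optimal when $n-1$ is a prime power. In general, reduction to the largest prime power $q\le n$ gives $M(n)\ge n+q-1$. By the prime-gap bound of [5], this is $2n-O(n^{0.525})$.

To my knowledge, no protocol with $2n-3$ names was known for any $n$. It was open whether $2n-2$ is optimal for every non-prime-power, and how large the saving can be.

### New results

For a prime $p$, write $n=\sum_i a_ip^i$ in base $p$, and put

$$s_p(n)=\sum_i a_i,\qquad s(n)=\min_p s_p(n),\qquad \delta_p(n)=a_0+\sum_{i\ge1,\ a_i>0}(2a_i-1).$$

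Note that $\delta_2(n)=s_2(n)$ and $\delta_p(n)\le 2s_p(n)-1$.

**Theorem 1.** For every $n$ and every prime $p$, $M(n)\ge 2n-\delta_p(n)$. Moreover, $M(n)\ge 2n-2$ if $n-2$ is a prime power.

**Theorem 2.** If $t\ge2$ and $s(n)\ge 5t-2$, then $M(n)\le 2n-1-t$.

**Corollary 3.**

1. For every $n\ge2$,
$$\frac{s(n)+3}{5}\ \le\ 2n-M(n)\ \le\ \min\{2s(n)-1,\ \log_2(n+1)\}.$$
2. For every $\varepsilon>0$, the integers with $2n-M(n)\ge(\log n)^{1-\varepsilon}$ have density one. In particular, for each constant $c$, $(2n-c)$-renaming is solvable for almost all $n$.
3. If $n$ is not a prime power and has the form $p^a+p^b$ with $a\ne b$, or the form $p^a+2$, then $M(n)=2n-2$.

For example, $M(15)=28$, $M(21)=40$ and $M(36)=70$. A direct computation gives $s(3956)=8$, so $(2n-3)$-renaming is solvable for $n=3956$.

The results do not give the exact value of $M(n)$ for every $n$. The first undecided case is $M(22)\in\{41,42\}$. Theorem 2 is an existence result, and I do not bound the running time.

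### The idea

Our lower bound loosely resembles Palamidessi's symmetry argument [19] against leader election in the asynchronous $\pi$-calculus. Independent steps commute, so whatever one process does can be repeated around its orbit under an automorphism of the network. The orbit therefore behaves as a unit. She treats several orbits of equal size by regrouping them into one.

Here we keep the orbits separate and count them. The number $s(n)$ is the least number of orbits of a permutation of prime-power order on $n$ processes. Our theorems say that each orbit is worth a constant number of names.

In renaming, IDs break the symmetry of any single execution. The symmetry survives in a signed count of executions modulo $p$, where a block of $p^a$ processes again behaves as a unit. For one block this is the counting method of [4, 10]. To combine several blocks we use cup products in the cohomology of the additive group.

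Conversely, processes that are told their orbits can save one name per orbit. We remove this advice by combining the solutions for different primes. That strategy is due to Özaydin [18] in the topological Tverberg problem. The invariant $s(n)$ also appears in Vassiliev's work on root finding [21]. The main additional difficulty here is to obtain a protocol rather than only a continuous map.

## 2. Standard tools

A point of the realization $|K|$ of a complex $K$ is a vector of barycentric coordinates. Its *support* is the set of vertices with positive coordinate.

Let $\Delta$ be the simplex on $[N]$, and let $I$ be its subcomplex of faces with at most $n$ vertices. The *carrier* of a face of a subdivision is the smallest face of $\Delta$ containing it. A subdivision is *chromatic* if each vertex has an ID belonging to its carrier and adjacent vertices have different IDs. A *naming* of a complex gives adjacent vertices different names.

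Let $\mathrm{Ch}^r$ be the $r$-fold standard chromatic subdivision. Its vertices are the views after $r$ rounds of immediate snapshots. The carriers of the vertices of any face of $\mathrm{Ch}^rI$ are nested.

We use atomic snapshots, approximate agreement inside a simplex, and the following forms of the asynchronous computability theorem [9, 12, 13, 20].

**(T1)** $M$-renaming is solvable if and only if $\mathrm{Ch}^rI$ has a naming with $M$ names for all sufficiently large $r$.

**(T2)** For every chromatic subdivision $K$ of $\Delta$, there is a wait-free protocol in which each participant obtains a vertex of $K$ with its own ID. These vertices form a face whose carrier consists of participants.

## 3. Proof of Theorem 1

### 3.1 Symmetric counts

**Lemma 4.** Let $M=M(n)$ and let $p$ be prime. There are functions $f_k:[M]^k\to\mathbb F_p$, for $0\le k\le n$, such that:

- $f_0=1$;
- $f_k$ vanishes on words with a repeated letter;
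- summing $f_k$ over any one coordinate gives $f_{k-1}$.

Tensors with equal marginals of this kind are called crystals in [11].

*Proof.* Take a naming of $\mathrm{Ch}^rI$ and let $\sigma\in I$. For a facet $F$ of $\mathrm{Ch}^r\sigma$, form the matrix whose row $i$ is the coordinate vector of the vertex with ID $i$. Let $\operatorname{sgn}F$ be the sign of its determinant. For $c\in[M]^\sigma$, let $f_\sigma(c)$ be the sum modulo $p$ of the signs of the facets named $c$. Put $f_\emptyset=1$.

Fix $j\in\sigma$, and group the facets by the face obtained on deleting the vertex with ID $j$. If that face is interior, it lies in two facets of opposite signs. Otherwise it is a facet of $\mathrm{Ch}^r(\sigma\setminus j)$, and it lies in one facet of $\mathrm{Ch}^r\sigma$, of the same sign. So summing $f_\sigma$ over coordinate $j$ gives $f_{\sigma\setminus j}$.

Order each $\sigma$ increasingly. The number of possible functions $f_\sigma$ is bounded independently of $N$ and $r$. For large $N$, Ramsey's theorem gives an $n$-set of IDs on whose subsets $f_\sigma$ depends only on $|\sigma|$. ∎

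### 3.2 Cohomology classes force names

Let $G$ be the additive group scheme over $\mathbb F_p$. It acts on polynomials by adding the same indeterminate $z$ to all variables. The standard injective resolution of the trivial module $\mathbb F_p$ is

$$R^j=\mathbb F_p[u_0,\dots,u_j],\qquad \partial P=\sum_{i=0}^{j+1}(-1)^iP(u_0,\dots,\widehat{u_i},\dots,u_{j+1}).$$

Thus $H^*(G,\mathbb F_p)$ is the cohomology of the translation-invariant polynomials. It is also graded by polynomial degree, called *weight*. Its structure is classical [15, I.4.27]:

$$H^*(G,\mathbb F_p)=\begin{cases}\mathbb F_2[\lambda_0,\lambda_1,\dots]&p=2,\\ \Lambda(\lambda_0,\lambda_1,\dots)\otimes\mathbb F_p[\beta_1,\beta_2,\dots]&p\text{ odd}.\end{cases}\tag{1}$$

Here $\lambda_i$ has degree 1, $\beta_i$ has degree 2, and both have weight $p^i$.

The class $\lambda_i$ comes from the identity $(u+z)^{p^i}=u^{p^i}+z^{p^i}$. This is the sense in which a block of $p^i$ processes acts as a unit: rotation permutes its nonempty proper subsets in orbits of size divisible by $p$.

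**Proposition 5.** If $H^j(G,\mathbb F_p)$ has a nonzero class of weight $n$, then $M(n)\ge2n-j$.

*Proof.* Put $M=M(n)$ and take the functions $f_k$ of Lemma 4.

*A second resolution.* Use variables $x_1,\dots,x_M$, and write $x_A=\prod_{c\in A}x_c$. Let $\Omega^l$ be spanned by the differential forms

$$x_A\,dx_{c_1}\wedge\dots\wedge dx_{c_l},\qquad c_1,\dots,c_l\notin A.$$

The complex $(\Omega^\bullet,d)$ is the tensor product of the $M$ complexes $\langle1,x_c\rangle\to\langle dx_c\rangle$. It is therefore a resolution of $\mathbb F_p$ by $G$-modules.

The subcomplex $R^\bullet_{\le n}$ of polynomials of degree at most $n$ is also a resolution. Indeed, the contracting homotopy that substitutes $0$ for the first variable does not raise degrees.

*A map of resolutions.* Define $\psi:R^l_{\le n}\to\Omega^l$ by

$$\psi(u_0^{k_0}\cdots u_l^{k_l})=\sum_{c\in[M]^k}f_k(c)\;x_{A_0}\,d(x_{A_1})\wedge\dots\wedge d(x_{A_l}).$$

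Here $k=\sum k_i$, and $A_0,\dots,A_l$ are the consecutive blocks of the word $c$, of lengths $k_0,\dots,k_l$. Only words without repetition contribute, so the value lies in $\Omega^l$. Also $\psi(1)=1$.

The $i$th term of $\partial$ inserts an empty block in position $i$. For $i\ge1$ this produces the factor $d(1)=0$, and for $i=0$ it produces $d\psi$. Hence $\psi\partial=d\psi$.

Translation sends $x_A$ to $\sum_{A'\subseteq A}z^{|A\setminus A'|}x_{A'}$. By the marginal property in Lemma 4, the contribution of a choice of subblocks depends only on their lengths $k'_i$. There are $\prod_i\binom{k_i}{k_i'}$ choices with given lengths. This matches the expansion of $\prod_i(u_i+z)^{k_i}$, so $\psi$ is $G$-equivariant.

*A nonzero invariant form.* For every resolution $E^\bullet$ of $\mathbb F_p$ there is a canonical map $H^j((E^\bullet)^G)\to H^j(G,\mathbb F_p)$, natural in the resolution. Apply this to

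$$R^\bullet\longleftarrow R^\bullet_{\le n}\longrightarrow\Omega^\bullet.$$

If $P$ is an invariant cocycle of weight $n$ representing the given class, then $\psi(P)$ represents the same class. So $\psi(P)\ne0$.

Choose a nonzero coefficient $h$ of this $j$-form. It is a translation-invariant multilinear polynomial, homogeneous of degree $n-j$, in $M-j$ variables. Let $x_A$ occur in $h$, and let $A^c$ be the complement of $A$ among these variables. Evaluating at indicator vectors gives

$$0\ne h(\mathbf 1_A)=h(\mathbf 1_A-\mathbf 1)=\pm h(\mathbf 1_{A^c}).$$

Thus $A^c$ contains the variables of a monomial of $h$. Hence $M-j\ge2(n-j)$. ∎

If $n<p$, the first claim of Theorem 1 is the trivial bound $M(n)\ge n$. Otherwise, by (1), the class

$$\prod_{i\ge1,\ a_i>0}\lambda_i\,\beta_i^{\,a_i-1}$$

is nonzero. (For $p=2$ no $\beta_i$ occurs.) It has weight $n-a_0$ and degree $\delta_p(n)-a_0$. So $M(n-a_0)\ge 2n-a_0-\delta_p(n)$.

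Finally, $M(k)\ge M(k-1)+1$. To see this, run one process alone until it decides, and start the others from the resulting memory state. Applying this $a_0$ times gives $M(n)\ge 2n-\delta_p(n)$.

### 3.3 The case $n=q+2$

Let $q$ be a power of $p$. Suppose that $2n-3=2q+1$ names suffice, and take a naming of $\mathrm{Ch}^rI$ with $N$ large.

Two IDs $i,j$ decide the same name when running alone. The path $\mathrm{Ch}^r\{i,j\}$ has odd length, so its names cannot alternate between two values. Hence some interior vertex $v$, say with ID $i$, has neighbours with different names $a,b$. Partition the $2q$ names other than that of $v$ into $q$-sets $T\ni a$ and $T'\ni b$.

For a set $\sigma$ of at most $q$ other IDs, consider the facets of $\mathrm{Ch}^r(\{i,j\}\cup\sigma)$ that contain $v$ and give $\sigma$ the names $c$. Let $f_\sigma(c)$ be the signed count modulo $p$ of those in which the name of $j$ lies in $T$.

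Deleting $j$ from a facet containing $v$ leaves an interior face, because the carrier of $v$ contains $j$. The pairing in Lemma 4 therefore shows that the count with $T'$ in place of $T$ is $-f_\sigma(c)$. The same pairing, for IDs in $\sigma$, gives the marginal property. Also $f_\emptyset=\pm1$.

Apply Ramsey's theorem as before, and put $P=\sum_c f_q(c)\,x_{c_1}\cdots x_{c_q}$. The equivariance computation above gives

$$P(x+z\mathbf 1)=P(x)\pm z^q .$$

If the $q$ processes use all of $T$, then $j$ has no name in $T$. So $P(\mathbf 1_T)=0$, and likewise $P(\mathbf 1_{T'})=0$. The polynomial $P$ does not involve the name of $v$. Taking $x=\mathbf 1_T$ and $z=-1$ now gives $0=\pm1$. This contradiction completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

Fix $N\ge n$ and put $M=2n-1-t$. Since $n\ge s(n)\ge5t-2$, we have $n\ge2t+2$. Call $\sigma\in I$ *small* if $|\sigma|<2t$, and *large* otherwise.

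Once $t$ participants have fixed names known to the rest, the classical algorithm can finish within $M$ names. Sections 4.1–4.5 construct a map that lets the processes reach such a state. Section 4.6 gives the protocol.

### 4.1 Assignments that name at least $t$ processes

Let $O$ be the complex whose faces are the sets of at most $n$ pairs $(i,c)\in[N]\times[M]$ with distinct IDs and distinct names. Let $O_\sigma$ be the subcomplex with IDs in $\sigma$. For a face $\alpha\in O_\sigma$, possibly empty, define the open sets

$$A_\sigma=\{y\in|O_\sigma|:|\operatorname{supp}y|\ge t\},\qquad S_\sigma(\alpha)=\{y\in|O_\sigma|:\operatorname{supp}y\supseteq\alpha\}.$$

**Lemma 6.** If $\sigma$ is large and $\nu=\lceil|\sigma|/2\rceil$, then $A_\sigma\cap S_\sigma(\alpha)$ is $(\nu-1)$-connected.

*Proof.* The space deformation retracts to the order complex of the faces that contain $\alpha$ and have at least $t$ vertices. If $|\alpha|\ge t$, this is a cone. So assume $|\alpha|<t$.

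Put $k=|\sigma|$. Then $k-t\ge\nu$ and $M-k\ge n-1-t\ge\nu$. The link in $O_\sigma$ of a face with $j<t$ vertices is a chessboard complex with $a=k-j\ge\nu+1$ rows and $b=M-j\ge2\nu+1$ columns. By [7], such a complex is $(\min\{a,b,\lfloor(a+b+1)/3\rfloor\}-2)$-connected. All these links are therefore $(\nu-1)$-connected.

For $|\alpha|<j\le t$, let $P_j$ be the order complex of the faces that contain $\alpha$ and have at least $j$ vertices. Then $P_{|\alpha|+1}$ is a subdivision of the link of $\alpha$. For $j<t$, the complex $P_j$ is obtained from $P_{j+1}$ by coning off subdivided links of the above kind. This does not change homotopy groups in degrees below $\nu$. Hence $P_t$ is $(\nu-1)$-connected. ∎

### 4.2 One naming for each prime

For each prime $p\le n$, write $n=\sum_\ell q_\ell$ as a sum of $s_p(n)$ powers of $p$. Let $L_p$ be the complex whose faces assign labels to some IDs, using label $\ell$ at most $q_\ell$ times. Its vertices are pairs $(i,\ell)$.

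By (T1) and the bound $M(k)\le2k-1$, for sufficiently large $r$ the following namings exist.

1. The part of $\mathrm{Ch}^rI$ with small carriers has a naming with $4t-3$ names.
2. Each $\mathrm{Ch}^rL_p$ has a naming with $\sum_\ell(2q_\ell-1)\le2n-s(n)$ names. Each label class ignores the others and runs its own renaming protocol on its own names.

Since $(4t-3)+(2n-s(n))\le M$, we can choose these namings within $[M]$, with the names in (1) disjoint from those in (2).

Call a vertex of $\mathrm{Ch}^rI$ *early* if its carrier is small, and *late* otherwise. Since carriers are nested, the early vertices of any face form a face with small carrier.

Define a complex $W$ as follows. Its vertices are the pairs $(v,c)$, where $v$ is a vertex of $\mathrm{Ch}^rI$, $c\in[M]$, and $c$ is the name from (1) if $v$ is early. Its faces are the faces of $\mathrm{Ch}^rI$ equipped in this way with distinct names. A vertex $(v,c)$ inherits the ID and the carrier of $v$. Keeping only IDs and names defines a simplicial map

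$$\mathrm{out}:W\to O$$

that is injective on each face.

There is also a simplicial map $g_p:\mathrm{Ch}^rL_p\to W$. It forgets the labels, and uses naming (1) on early vertices and naming (2) on late ones. We regard it as a continuous map $|L_p|\to|W|$.

### 4.3 A subdivision containing the exceptional faces

Let $B\subseteq W$ consist of the faces that have fewer than $t$ vertices or have only early vertices.

Define $\pi:|W|\to|I|$, affine on faces, as follows. Send each early vertex to its position in $\mathrm{Ch}^rI$. Send each late vertex to a generic point in the relative interior of its carrier. A large carrier has dimension at least $2t-1$. We can therefore arrange that the image of a late vertex never lies in the affine hull of the images of at most $2t-3$ other vertices.

**Lemma 7.** The map $\pi$ embeds $|B|$. There is a chromatic subdivision $K$ of $\Delta$ that contains this copy of $B$, with its IDs, as an induced subcomplex.

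*Proof.* The map $\pi$ embeds the early subcomplex. Suppose $\pi(w)=\pi(w')$ for $w,w'\in|B|$, and that one of the two supports contains a late vertex. The common image then lies in no small face, so both supports contain late vertices. Each support thus has fewer than $t$ vertices. By genericity, the late coordinates of $w$ and $w'$ agree. Their early parts then have equal weight and equal image, so they agree too.

We use two extension results.

- A geometric simplicial complex inside a simplex is a subcomplex of some triangulation of that simplex. This is Bing's extension lemma [6, §I.2], stated in all dimensions in [1, §5.1].
- Suppose a subcomplex of a complex of dimension at most $k-1$ is properly coloured with $k$ colours. After stellar subdivisions at faces outside the subcomplex, the colouring extends to a proper $k$-colouring [14, Theorem 3.1].

Proceed over the faces $\sigma$ of $\Delta$ by increasing dimension. Take the union of the triangulation already built on $\partial\sigma$ and the part of $B$ in $\sigma$. Extend it to a triangulation of $\sigma$. Make this union an induced subcomplex by starring the other faces whose vertices all lie in it. Then extend the IDs, using the colour set $\sigma$. These last subdivisions keep the subcomplex induced. ∎

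From now on we keep only the part of $K$ that subdivides $I$.

### 4.4 A signed solution of degree one

For a space $Y$, put

$$QY=\operatorname{colim}_d\ \Omega^d(Y_+\wedge S^d).$$

An element is represented by a based map $S^d\to Y_+\wedge S^d$. Its *degree* is the degree of the composite to $S^d$. It *lies over* $Y'\subseteq Y$ if its image lies in $Y'_+\wedge S^d$. Loop concatenation and reversal add and negate degrees, and they preserve the property of lying over $Y'$.

**Lemma 8.** For every $\varepsilon>0$ there are a continuous map $\Gamma:|I|\to Q|W|$ with values of degree 1 and a compact set $E\subseteq|I|\times|W|$ with the following properties. Each $\Gamma(x)$ lies over $\{w:(x,w)\in E\}$, and every $(x,w)\in E$ satisfies:

- **(a)** the carrier of each vertex of $\operatorname{supp}w$ is contained in $\operatorname{supp}x$;
- **(b)** $\|\pi(w)-x\|<\varepsilon$.

*Proof.* For a prime $p\le n$, put $m_p=n!/\prod_\ell q_\ell!$. Legendre's formula shows that $p\nmid m_p$. Each $m_p$ divides $n!$, so these numbers have greatest common divisor 1. It suffices to construct a map of degree $m_p$ for each $p$ and then take an integer combination.

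*Step 1: labellings as factorizations.* Identify monic complex polynomials with their coefficient vectors. Multiplying monic polynomials of degrees $q_\ell$ defines a polynomial map

$$\mu:\mathbb C^n=\prod_\ell\mathbb C^{q_\ell}\longrightarrow\mathbb C^n .$$

It is proper, because bounded coefficients give bounded roots. A generic fibre has $m_p$ points, so $\mu$ has degree $m_p$.

Choose distinct complex numbers $\zeta_1,\dots,\zeta_N$ of modulus one. For $y\in\Delta$ put

$$P_y(T)=\sum_{j=0}^n(-1)^je_j(y_1\zeta_1,\dots,y_N\zeta_N)\,T^{n-j},$$

where $e_j$ is the elementary symmetric polynomial. For $y\in|I|$, the nonzero roots of $P_y$ are the distinct numbers $y_i\zeta_i$ with $i\in\operatorname{supp}y$. Let

$$Z=\{(y,\xi)\in|I|\times\mathbb C^n:\mu(\xi)=P_y\}.$$

A point of $|L_p|$ is a point $y\in|I|$ together with an admissible labelling of its support. Put the root $y_i\zeta_i$ into the factor given by the label of $i$, and pad the factors with zero roots. This is a continuous bijection $|L_p|\to Z$, and hence a homeomorphism.

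So $g_p$ becomes a map $g_p:Z\to|W|$. It satisfies $\operatorname{supp}\pi g_p(y,\xi)\subseteq\operatorname{supp}y$.

*Step 2: a proper map of Euclidean spaces.* Apply Tietze's theorem face by face to extend $\pi g_p$ to a map $H_0:\Delta\times\mathbb C^n\to\Delta$ with $\operatorname{supp}H_0(y,\xi)\subseteq\operatorname{supp}y$. Put

$$H=(1-\tau)H_0+\tau y,\qquad \tau=\min\{1,\operatorname{dist}((y,\xi),Z)\}.$$

Then $H=\pi g_p$ on $Z$, and $\operatorname{supp}H(y,\xi)=\operatorname{supp}y$ off $Z$.

For $y$ in the affine hull of $\Delta$, let $\bar y$ be the nearest point of $\Delta$. Define a self-map of the Euclidean space $\operatorname{aff}\Delta\times\mathbb C^n\cong\mathbb R^d$ by

$$\Phi(y,\xi)=\bigl(H(\bar y,\xi)+y-\bar y,\ \ \mu(\xi)-P_{\bar y}\bigr).$$

It differs from $(y,\mu(\xi))$ by a bounded map. So it is proper and has degree $m_p$.

We claim that

$$\Phi^{-1}(|I|\times\{0\})=Z,\qquad \Phi|_Z=(\pi g_p,0).\tag{2}$$

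The second statement is immediate. For the first, suppose $y\notin\Delta$. The functional $\langle\,\cdot\,,y-\bar y\rangle$ attains its maximum over $\Delta$ on the whole face $\operatorname{supp}\bar y$, and this face contains $H(\bar y,\xi)$. So the first component of $\Phi(y,\xi)$ lies outside $\Delta$.

Now suppose $y\in\Delta$ and $\Phi(y,\xi)\in|I|\times\{0\}$. Then $\mu(\xi)=P_y$. If $(y,\xi)\notin Z$, then $\operatorname{supp}y=\operatorname{supp}H(y,\xi)$, so $y\in|I|$. This puts $(y,\xi)$ in $Z$ after all, which proves (2).

*Step 3: the Pontryagin–Thom collapse.* Since $|W|$ is a finite polyhedron, $g_p$ extends to a neighbourhood of $Z$. Let $\varepsilon'>0$. By (2) and properness, there is $\varrho>0$ such that, for all $x\in|I|$,

$$\|\Phi(u)-(x,0)\|\le\varrho\quad\Longrightarrow\quad g_p(u)\text{ is defined and }\|\pi g_p(u)-x\|<\varepsilon'.\tag{3}$$

Let $\theta:|W|\to|W|$ replace each coordinate $a$ by $\max\{a-\eta,0\}$ and then rescale. Choose $0<\eta<1/n$ so small that $\|\pi\theta-\pi\|<\varepsilon/2$. Let $\kappa$ be the least positive coordinate of the image under $\pi$ of any vertex. Take $\varepsilon'<\min\{\varepsilon/2,\eta\kappa\}$.

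In the situation of (3), a vertex whose carrier is not contained in $\operatorname{supp}x$ has coordinate less than $\varepsilon'/\kappa<\eta$ in $g_p(u)$. So $w=\theta g_p(u)$ satisfies (a) and (b). The pairs $(x,w)$ arising in this way form a compact set.

Let $\chi:\mathbb R^d\cup\{\infty\}\to S^d$ be the degree-one map that collapses the complement of the open $\varrho$-ball. Define

$$\Gamma_p(x)(u)=\theta g_p(u)\wedge\chi\bigl(\Phi(u)-(x,0)\bigr),$$

with value the base point when the second factor is the base point. This map is continuous in $(x,u)$ and has degree $m_p$. ∎

### 4.5 From a signed solution to a map

A simplex $\gamma$ of the barycentric subdivision $\operatorname{sd}K$ is a chain $\varphi_0\subset\dots\subset\varphi_l$ of nonempty faces of $K$. Write $\varphi\cap B$ for the set of vertices of $\varphi$ that belong to $B$. It is a face of $B$, because $B$ is induced. Put

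$$\sigma(\gamma)=\text{the carrier of }\varphi_l,\qquad \alpha(\gamma)=\mathrm{out}(\varphi_0\cap B),\qquad S(\gamma)=S_{\sigma(\gamma)}(\alpha(\gamma)).$$

Put $A(\gamma)=A_{\sigma(\gamma)}$ if $\sigma(\gamma)$ is large, and $A(\gamma)=\emptyset$ otherwise. Both $A(\gamma)$ and $S(\gamma)$ increase with $\gamma$.

Let $C\subseteq\operatorname{sd}K$ consist of the chains of faces not in $B$. Every face of $K$ with small carrier lies in $B$, so $\sigma(\gamma)$ is large for all $\gamma\in C$.

**Lemma 9.** There is a continuous map $g:|C|\to|O|$ with $g(|\gamma|)\subseteq A(\gamma)\cap S(\gamma)$ for every $\gamma\in C$.

The proof is a stable-range argument of a standard type; compare [16]. A *system* $Y$ assigns a space $Y(\gamma)$ to each simplex, functorially for inclusions. A *section* is a compatible family of maps $|\gamma|\to Y(\gamma)$. We use three standard facts; see [17] for the underlying theorems.

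**(H1) Lifting.** Suppose a map of systems $Y\to Y'$ is $(\dim\gamma)$-connected at each $\gamma$. Then every section of $Y'$ is homotopic, through sections, to the image of a section of $Y$. This follows by induction on simplices, using homotopy extension.

**(H2) Stable excision.** For open subsets $A,S$ of a polyhedron, $Q(A\cap S)$ is weakly equivalent to the homotopy pullback of $QA\to Q(A\cup S)\leftarrow QS$. Also, $QS\to Q(A\cup S)$ is $k$-connected if $H_i(A\cup S,S)=0$ for $i\le k$.

**(H3) Freudenthal's theorem.** Let $Q_1$ denote the degree-one part of $Q$. If $Y$ is $(\nu-1)$-connected, with $\nu\ge2$, then the natural map
$$Y\times Q_1(\mathrm{pt})\to Q_1Y,\qquad (y,u)\mapsto y\wedge u,$$
is $(2\nu-1)$-connected. Indeed, on homotopy fibres over $Q_1(\mathrm{pt})$ it is the stabilization map $Y\to\Omega^\infty\Sigma^\infty Y$.

*Proof of Lemma 9.*

*Step 1: a section of $Q(A\cup S)$.* Each closed simplex $|\gamma|$ lies in the open star of $\varphi_0$ in $K$. Choose $\varepsilon$ so that, for every $\gamma$, the $\varepsilon$-neighbourhood of $|\gamma|$ in $|I|$ also lies in that star. Apply Lemma 8.

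Let $x\in|\gamma|$ and $(x,w)\in E$. By (a), $\mathrm{out}(w)\in|O_{\sigma(\gamma)}|$. There are two cases.

- If $w\notin|B|$, its support has at least $t$ vertices, one of which is late. By (a), $\sigma(\gamma)$ is large. So $\mathrm{out}(w)\in A(\gamma)$.
- If $w\in|B|$, its support is a face of $K$. By (b), this face contains $\varphi_0$. So $\varphi_0\in B$ and $\mathrm{out}(w)\in S(\gamma)$.

Thus $\Gamma'=Q(\mathrm{out})\circ\Gamma$ is a degree-one section of $Q(A\cup S)$ on $\operatorname{sd}K$. On $C$ the second case cannot occur, so there $\Gamma'$ is a section of $QA$.

*Step 2: deforming $\Gamma'$ to a section of $QS$.* First let $\gamma\in\operatorname{sd}B$. If $\sigma(\gamma)$ is small, then $A(\gamma)\cup S(\gamma)=S(\gamma)$. If it is large, then $\varphi_l$ has fewer than $t$ vertices, so $\dim\gamma\le t-2$. In that case Lemma 6, applied to $\alpha(\gamma)$ and to $\emptyset$, gives

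$$H_i(A\cup S,S)\cong H_i(A,A\cap S)=0\qquad(i\le t-1).$$

By (H1) and (H2), the required deformation exists on $\operatorname{sd}B$.

Next let $U$ be the order complex of the faces of $K$ that meet $B$. The map $\rho(\varphi)=\varphi\cap B$ retracts $U$ onto $\operatorname{sd}B$. Since $\rho(\varphi)\subseteq\varphi$, there is the usual order homotopy from the identity to $\rho$. It moves $|\gamma|$ through chains of faces that contain $\varphi_0\cap B$ and are contained in $\varphi_l$. For such chains, the sets $A$ and $S$ are contained in $A(\gamma)$ and $S(\gamma)$. So on $U$, the section $\Gamma'$ is homotopic through sections to $\Gamma'\circ\rho$, and hence to a section of $QS$.

Extend this homotopy over the remaining simplices. For those, $\alpha(\gamma)=\emptyset$, so again $A(\gamma)\cup S(\gamma)=S(\gamma)$. The homotopy therefore ends in a section of $QS$ on all of $\operatorname{sd}K$.

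*Step 3: intersecting and desuspending.* On $C$ we now have a section of $QA$, a section of $QS$, and a homotopy between them in $Q(A\cup S)$. Together they form a section of the homotopy pullback. By (H2) and (H1), the system $Q_1(A\cap S)$ has a section on $C$.

For $\gamma\in C$, put $\nu=\lceil|\sigma(\gamma)|/2\rceil$. Then $\dim\gamma\le|\sigma(\gamma)|-1\le2\nu-1$. By Lemma 6, (H3) and (H1), the system $(A\cap S)\times Q_1(\mathrm{pt})$ has a section. Its first component is the required map $g$. ∎

### 4.6 The protocol

By compactness there is $\eta>0$ with the following property. For every $\gamma\in C$ and $y\in|\gamma|$, at least $t$ coordinates of $g(y)$ exceed $2\eta$, and these include all coordinates in $\alpha(\gamma)$.

Process $i$ runs three phases, each in its own memory.

**Phase 1.** Use (T2) to obtain a vertex $v_i$ of $K$. Write it and take a snapshot. The vertices seen form a face $\varphi_i$ of $K$. If $\varphi_i\in B$, decide the name of $v_i$.

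**Phase 2.** Otherwise, run approximate agreement in $|C|$, starting from the vertex $\varphi_i$. Snapshots are nested, so the inputs of all processes entering this phase form a simplex $\gamma$ of $C$. Obtain a point $y_i\in|\gamma|$. Fix the precision in advance so that any two points $g(y_i),g(y_j)$ differ by less than $\eta$ in every coordinate. If some coordinate $(i,c)$ of $g(y_i)$ exceeds $\eta$, decide $c$.

**Phase 3.** Otherwise, publish the face $\alpha_i=\operatorname{supp}g(y_i)$. Then repeat the following version of the loop of [2].

1. Take a snapshot, and let $\alpha$ be the intersection of the published faces. Say that a process *holds* its latest proposal, if it has made one. Otherwise it holds its name in $\alpha$, if it has one.
2. If $i$ has a proposal that no other process holds, decide it.
3. Otherwise, let $k$ be the rank of $i$ among the IDs that have published a face. Propose the $k$th smallest name not held by another process.

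**Phases 1 and 2 are safe.** Suppose $i$ decides in Phase 1 and $j$ enters Phase 2. Then $\varphi_i\in B$ and $\varphi_j\notin B$. Snapshots are nested, so $\varphi_i\subset\varphi_j$. Hence every pair (ID, name) decided in Phase 1 belongs to $\alpha(\gamma)$.

By this and the choice of precision,

> every pair decided in Phase 1 or 2 belongs to $\operatorname{supp}g(y_j)$ for every $j$ that obtains a point $y_j$. $\qquad(*)$

These supports are faces of $O$, so the decided names are distinct. If nobody obtains a point $y_j$, all decisions come from the largest snapshot that lies in $B$, and again they are distinct.

**Phase 3 is safe.** By $(*)$, a process that decides in Phase 1 or 2 holds its name in every Phase 3 snapshot. So no Phase 3 process decides that name. If two processes decide in Phase 3, the one whose final snapshot is later sees the other's final proposal. Their names therefore differ.

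**There are enough names.** Fix any $j$ that obtains a point $y_j$. At least $t$ coordinates of $g(y_j)$ exceed $2\eta$, and they belong to $t$ distinct participants. None of these participants enters Phase 3, since its coordinate exceeds $\eta$ at its own point. So every rank in Phase 3 is at most $n-t$.

Only participants hold names, and each holds at most one. At least $M-(n-1)=n-t$ names are therefore available in step 3.

**The protocol is wait-free.** Phases 1 and 2 are wait-free. Suppose some processes loop forever in Phase 3, and call them *live*. Eventually the published faces and the names held by all other processes stop changing. Let $z_1<z_2<\cdots$ be the names not held by those other processes.

From some time on, the current proposal of a live process of rank $k$ is at least $z_k$. Let $i$ be the live process of least rank $k_0$. All other live processes then hold names larger than $z_{k_0}$. So $i$ proposes $z_{k_0}$ and decides it at its next snapshot, a contradiction.

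This proves Theorem 2. ∎

## 5. Proof of Corollary 3

**Part 1.** The upper bound follows from Theorem 1, since $\delta_p(n)\le2s_p(n)-1$ and $\delta_2(n)=s_2(n)\le\log_2(n+1)$.

For the lower bound there are three cases.

- If $s(n)\le2$, use $M(n)\le2n-1$.
- If $3\le s(n)\le7$, then $n$ is not a prime power, and $M(n)\le2n-2$ by [10].
- If $s(n)\ge8$, apply Theorem 2 with $t=\lfloor(s(n)+2)/5\rfloor$. Then $t+1\ge(s(n)+3)/5$.

**Part 2.** We may assume $\varepsilon<1$. Put $h=\lfloor(\log x)^{1-\varepsilon/2}\rfloor$. By Part 1, it suffices to show that only $o(x)$ integers $n\le x$ have $s(n)\le h$.

For each prime $p\le\sqrt x$, the number of $n\le x$ with $s_p(n)\le h$ is at most $\binom{\lfloor\log_2x\rfloor+1+h}{h}=x^{o(1)}$. These primes contribute at most $x^{1/2+o(1)}$ integers in total.

If $p>\sqrt x$ and $s_p(n)\le h$, then $n=ap+b$ with $0\le a,b\le h$. By Chebyshev's bound on the number of primes, the number of such $n\le x$ is at most

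$$(h+1)\Bigl(1+\sum_{a=1}^hO\Bigl(\frac{x}{a\log x}\Bigr)\Bigr)=O\Bigl(\frac{x\,h\log h}{\log x}\Bigr)=o(x).$$

**Part 3.** If $n=p^a+p^b$ with $a\ne b$, then $\delta_p(n)=2$. In both stated cases, Theorem 1 therefore gives $M(n)\ge2n-2$. The matching upper bound is [10]. ∎
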